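\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\def\A{{\mathbf A}}\def\F{{\mathbf F}}\def\G{{\mathbf G}}
\def\P{{\mathbf P}}\def\Q{{\mathbf Q}}\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}\def\E{{\mathbf E}}
\def\cX{{\mathscr X}}\def\cY{{\mathscr Y}}\def\cV{{\mathscr V}}
\def\cT{{\mathscr T}}\def\cO{{\mathscr O}}
\let\leq\leqslant \let\geq\geqslant \let\phi\varphi
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\rk}{rk}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Points of bounded height in families]
{Points of bounded height on families of\\ equivariant compactifications\\ of vector groups}
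\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant and outside a thin set, for total spaces of families of equivariant compactifications of vector groups whose fibres have rational singularities. The base can be any Fano variety with well distributed rational points, such as a projective space or a complete intersection in Birch's range. The total space need not have a dense orbit under any group.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $V$ be a smooth projective rationally connected variety over $\Q$ with a rational point and big anticanonical class, and let $H_V$ be the height attached to an adelic metric on $K_V^{-1}$. The conjecture of Manin \cite{FMT,BM}, in the form given to it by Peyre \cite{Pe95,Pe03}, asks for a thin set $\cT\subset V(\Q)$ such that, for every continuous function $\Phi$ on $V(\A)$,
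\begin{equation}\tag{MP}
\sum_{\substack{x\in V(\Q)\setminus\cT\\ H_V(x)\leq B}}\Phi(x)
=\Big(\alpha(V)\beta(V)\int_{V(\A)^{\Br}}\Phi\,d\tau_V+o(1)\Big)B(\log B)^{\varrho-1}.
\end{equation}
Here $\varrho=\rk\Pic(V)$, $\tau_V$ is the Tamagawa measure, and
\[
\alpha(V)=\frac1{(\varrho-1)!}\int_{\Eff(V)^\vee}e^{\langle K_V,u\rangle}du,
\qquad \beta(V)=\#H^1(\Q,\Pic\overline V).
\]
The validity of (MP) does not depend on the metric \cite[\S3]{Pe95}.

The two classical sources of examples are the circle method \cite{Bi} and harmonic analysis on a group acting with a dense orbit. Chambert-Loir and Tschinkel observed that equivariant compactifications of \emph{vector groups} have a feature of each class: their Picard rank can be large, and they have moduli. In \cite{CT1} they treated the blow-up of $\P^m$ along a smooth hypersurface of a hyperplane, and in \cite{CT2} all smooth projective equivariant compactifications of $\G_a^m$. For other groups and homogeneous spaces, see the recent preprint \cite{Hom}.

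Since these varieties deform, one may ask about the \emph{total space} of a deformation. It has no dense orbit in general. Moreover, the Picard rank of the fibres may jump on a Zariski dense set, which is how Batyrev and Tschinkel \cite{BT96} showed that $\cT$ cannot always be taken closed. They also proposed to count points on a fibration by summing over its fibres \cite{BT98}. This has been done for particular fibrations with jumping Picard rank, notably for the quadric bundles of \cite{BHB} and \cite{BBH}. We do it here for families of compactifications of vector groups, with no restriction on the dimension or the Picard rank of the fibres, or on the degree of the discriminant.

We first describe the bases. A smooth Fano variety $Y$ over $\Q$, of positive dimension and with a rational point, is called \emph{admissible} if it satisfies (MP) with some thin set $\cT_0$ and if, for some anticanonical height $H_Y$, some projective model $\cY$ and some $\eta>0$, the following condition of Siegel--Walfisz type holds. For every $A>0$, every squarefree $q\leq(\log B)^A$ prime to a fixed integer, and every $\Upsilon\subset\cY(\Z/q\Z)$,
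\begin{equation}\tag{SW}
\frac{\#\{y\notin\cT_0\,;\,H_Y(y)\leq B,\ y\bmod q\in\Upsilon\}}
{\#\{y\notin\cT_0\,;\,H_Y(y)\leq B\}}
=\frac{\#\Upsilon}{\#\cY(\Z/q\Z)}+O_A\big((\log B)^{-\eta}\big).
\end{equation}
Projective spaces are admissible. So are the smooth complete intersections with a rational point to which Birch's theorem applies. For these examples (MP) is in \cite{Pe95}, and (SW) holds with an error $O(q^MB^{-\eta})$, see \cite[\S1.3]{ELS}.

By a \emph{family of equivariant compactifications} over $Y$ we mean a smooth projective variety $X$ with a flat morphism $\pi:X\to Y$ having geometrically integral fibres, together with an action of a vector bundle $\cV$ of rank $m\geq1$, viewed as a group scheme over $Y$, such that some stable open subset $U\subset X$ is a $\cV$-torsor over $Y$. We require that $\cV$ be generically generated by its global sections and that $c_1(\cV)$ be a rational multiple of $K_Y$. The main example is the trivial bundle: $\G_a^m$ acts on $X$ with a dense orbit in each fibre. Our main result is:

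\begin{Thm}\label{main}
Let $X$ be a family of equivariant compactifications over an admissible variety. If the fibres have rational singularities, then $X$ satisfies \textup{(MP)}.
\end{Thm}

The thin set is explicit, see \S\ref{sec:geom}. One inequality holds whatever the singularities are.

\begin{Thm}\label{lower}
For any family $X$ of equivariant compactifications over an admissible variety, the number of points of height $\leq B$ outside this thin set is at least
\[
\big(\alpha(X)\beta(X)\tau_X(X(\A)^{\Br})+o(1)\big)B(\log B)^{\rk\Pic(X)-1}.
\]
\end{Thm}

For the varieties of \cite{CT1}, Theorem~\ref{main} takes the following form.

\begin{Cor}\label{cor}
Let $Y$ be admissible, let $m\geq2$, and let $Z$ be a smooth divisor in $\P^{m-1}\times Y$ which contains no fibre $\P^{m-1}\times\{y\}$. Then the blow-up of $\P^m\times Y$ along $Z$ satisfies \textup{(MP)}.
\end{Cor}

Theorem~\ref{main} also covers smooth Fano varieties on which every dense open subset has too many rational points, see \S\ref{sec:ex}.

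On each fibre we apply the Poisson formula as in \cite{CT1,CT2}. The difficulty is uniformity. Fibres of height up to a power of $B$ contribute to the main term, so we cannot lose any power of the height of the fibre, and we shall lose only a power of $\log\log B$. At the places where the fibre is close to a singular one, we deduce this from the theorems of Aizenbud--Avni, Reiser and Cluckers--Glazer--Hendel on direct images of measures, applied to an auxiliary morphism. At the other places one meets Dedekind zeta functions of fields varying with the fibre. For these we use the zero-free half-plane established in preprints of 2026 (Theorem~\ref{qrh}). Unlike \cite{CT1}, we obtain only the leading term of the counting function.

\section{Geometry and heights of the family}\label{sec:geom}

Let $\pi:X\to Y$ be a family of equivariant compactifications over an admissible variety. Put $t=\rk\Pic(Y)$. Choose sections $e_1,\dots,e_m$ of $\cV$ which generate it generically. They define an action of $G=\G_a^m$ on $X$ and a non-zero section $e$ of $\det\cV$. Hence $c_1(\cV)=-(\lambda-1)K_Y$ with $\lambda\geq1$.

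Since $U$ is affine over $Y$, its complement $D$ is a divisor. Every prime divisor of $X$ which does not dominate $Y$ is the pull-back of a prime divisor of $Y$, and $D$ contains no fibre. Thus the irreducible components $D_1,\dots,D_b$ of $D$ dominate $Y$. Let $k_i$ be the algebraic closure of $\Q$ in $\Q(D_i)$.

The morphism $\pi$ is smooth outside a subset of codimension $\geq2$. The determinant of the infinitesimal action $\pi^*\cV\to T_{X/Y}$ is invertible on $U$ and vanishes along each $D_i$. It gives integers $\rho_i\geq1$ and an isomorphism
\begin{equation}\label{can}
K_X^{-1}\simeq\cO\big(\textstyle\sum\rho_iD_i\big)\otimes\pi^*(\det\cV\otimes K_Y^{-1}).
\end{equation}

\begin{prop}\label{geom}
The variety $X$ is rationally connected, its anticanonical class is big, and $\rk\Pic(X)=b+t$. One has $\beta(X)=\beta(Y)$, $X(\A)^{\Br}=\pi^{-1}(Y(\A)^{\Br})$ and
\[
\alpha(X)=\frac{(t-1)!\,\alpha(Y)}{(b+t-1)!\,\lambda^t\prod\rho_i},\qquad
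L(s,\Pic\overline X)=L(s,\Pic\overline Y)\prod_i\zeta_{k_i}(s).
\]
\end{prop}

\begin{proof}
The generic fibre of $U$ is an affine space. So $X$ is birational over $Y$ to $\P^m\times Y$, whence it is rationally connected and $\Br(X)=\pi^*\Br(Y)$. An affine space has trivial Picard group and constant units. Therefore $\Pic\overline X$ is the direct sum of $\pi^*\Pic\overline Y$ and of the permutation module on the components of $\overline D$. This gives the rank, $\beta$ and the $L$-function.

The group $G$ has a rational fixed point in every non-empty complete linear system. A $G$-invariant prime divisor is one of the $D_i$ or comes from $Y$. Hence $\Eff(X)=\bigoplus\R_+D_i\oplus\pi^*\Eff(Y)$. By \eqref{can}, $-K_X=\sum\rho_iD_i-\lambda\pi^*K_Y$ lies in the interior of this cone, and the formula for $\alpha$ follows.
\end{proof}

\subsection*{The boundary of the fibres}
Choose a dense affine open subset $Y^\circ\subset Y$ over which $\pi$ is smooth and the $e_j$ form a basis, and fix an equivariant isomorphism $U|_{Y^\circ}\simeq G\times Y^\circ$. We write $(x,y)$ for its points. Let $Y_i$ be the normalization of $Y^\circ$ in the algebraic closure of $\Q(Y)$ in $\Q(D_i)$. After shrinking $Y^\circ$, the covers $Y_i\to Y^\circ$ are finite \'etale, and there are dense open subsets $D_i^\circ\subset D_i$ such that:
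\begin{itemize}
\item $D_i^\circ$ meets no other component of $D$, and is smooth over $Y_i$ with geometrically integral fibres;
\item the fibres of $D\setminus\bigcup D_i^\circ$ over $Y^\circ$ have dimension $\leq m-2$.
\end{itemize}
For $y\in Y^\circ(\Q)$, let $K_{i,y}$ be the \'etale algebra of the fibre of $Y_i$ at $y$. Let $\cT$ be the union of $\cT_0$, of $(Y\setminus Y^\circ)(\Q)$ and of the set of $y$ for which some $K_{i,y}$ is not a field. This set is thin \cite[\S3.3]{Se}. The thin set in Theorems \ref{main} and \ref{lower} is $D(\Q)\cup\pi^{-1}(\cT)$.

\subsection*{Heights and measures}
Give each $\cO(D_i)$ an adelic metric, smooth at infinity and locally constant at the finite places, for which the canonical section $1_{D_i}$ has norm $\leq1$. Set
\[
H_v=\prod_i\|1_{D_i}\|_v^{-\rho_i}\geq1,\qquad H=\prod_vH_v .
\]
Metrize $\det\cV$ so that its height is $H_Y^{\lambda-1}$, and $K_X^{-1}$ through \eqref{can}. Then
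\[
H_X(x,y)=H(x,y)H_Y(y)^\lambda .
\]
The local Tamagawa measures satisfy $\tau_{X,v}=\int\mu_{y,v}\,d\tau_{Y,v}(y)$, where
\[
d\mu_{y,v}=\|e(y)\|_v\,H_v(x,y)^{-1}dx\qquad(y\in Y^\circ(\Q_v)).
\]
This is the measure on $X_y(\Q_v)$ given by the metric on the relative canonical bundle. As $\pi$ is smooth and proper over $Y^\circ$, the integral of a continuous function against $\mu_{y,v}$ is continuous in $y\in Y^\circ(\Q_v)$.

Let $S$ be a finite set of places containing $\infty$, outside which all the data above spread out with the same properties and the metrics come from the models. We denote the models by $\cX$, $\cY$, $\cY^\circ$, $\cY_i$, and reduction modulo $p$ by a bar. For $p\notin S$, the residue disc in $X_y(\Q_p)$ of any smooth $\F_p$-point of $\cX_{\bar y}$ has $\mu_{y,p}$-measure $p^{-m}$.

It suffices to prove (MP) for $\Phi=\prod\Phi_v$, where $\Phi_v\geq0$, $\Phi_\infty$ is smooth, $\Phi_p$ is locally constant and, after enlarging $S$, $\Phi_p=1$ for $p\notin S$. Indeed, these functions span a dense subspace. We fix such a $\Phi$. Implied constants, and the constants denoted by $C$, may depend on the choices made so far, but never on $y$ or on $p$.

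\subsection*{Fourier transforms}
Let $\psi=\prod\psi_v$ be the standard character of $\A/\Q$. For $a\in\Q^m$, put
\[
I_v(y,s,a)=\int\Phi_v\,H_v^{1-s}\,\psi_v(\langle a,x\rangle)\,d\mu_{y,v},
\qquad w_v(y)=I_v(y,1,0).
\]
The bundles $\cO(D_i)$ are $G$-linearized, with $1_{D_i}$ invariant, and $X(\Q_p)$ is compact. Hence $H_p$ and $\Phi_p$ are invariant under an open subgroup of $G(\Q_p)$, which we may take to be $\Z_p^m$ if $p\notin S$. So there is a lattice $\Lambda\subset\Z[S^{-1}]^m$, independent of $y$, such that for $a\notin\Lambda$ some $I_p(y,s,a)$ vanishes identically.

\section{Uniform bounds for the local Fourier transforms}\label{sec:unif}

From now on, and until the proof of Theorem~\ref{lower}, we assume that the fibres of $\pi$ have rational singularities. A morphism of smooth varieties is called (FRS) if it is flat and its geometric fibres have rational singularities. We need the following results.

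\begin{thm}\label{frs}
Let $\phi:M\to N$ be an \textup{(FRS)} morphism of smooth geometrically integral varieties over $\Q$, of relative dimension $n$.
\begin{enumerate}
\item \textup{(\cite[Th.~3.4]{AA} for $v$ finite, \cite{Re} for $v=\infty$.)} The direct image of a smooth compactly supported measure on $M(\Q_v)$ has continuous density.
\item \textup{(\cite[Th.~A]{CGH}.)} Fix a model of $\phi$ of finite type over $\Z$. The direct image of the canonical measure of $M(\Z_p)$ has density $\leq C$ with respect to that of $N(\Z_p)$, and
\[
\big|p^{-kn}\#\phi^{-1}(y)-p^{-n}\#\phi^{-1}(\bar y)\big|\leq C/p
\qquad\big(y\in N(\Z/p^k\Z)\big),
\]
with $C$ independent of $p$, $k$ and $y$.
\end{enumerate}
\end{thm}

Applied to $\pi$, this bounds $I_v$ for $\Re(s)\geq1$. To cross the line $\Re(s)=1$, we must show that $\mu_{y,v}$ does not concentrate near $D$ when the fibre degenerates. We use many copies of $X$, in the spirit of the convolutions of Glazer and Hendel \cite{GH}.

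\begin{lem}\label{aux}
Let $W\subset X$ be a non-empty open subset on which $\sum\rho_iD_i$ has an equation $f$. For $n$ large enough, the morphism
\[
\phi:W^n\times\mathbb A^n\to Y^n\times\mathbb A^1,\qquad
\big((x_j),(u_j)\big)\mapsto\Big((\pi(x_j)),\ \sum_ju_jf(x_j)\Big)
\]
is \textup{(FRS)}.
\end{lem}

\begin{proof}
The fibres of $\pi$ are Gorenstein with rational singularities, hence canonical \cite[5.24]{KM}, and $f$ vanishes identically on none of them. By noetherian induction on $Y$, there is $n_0$ such that every geometric fibre $W_y$ has a resolution on which the divisor of $f$ has simple normal crossings and multiplicities $\leq n_0$. Take $n>n_0\geq1$.

Let $P=\prod_jW_{y_j}$ be a product of $n$ non-empty fibres, and $f_j=f(x_j)$. The variety $P$ is canonical. The fibres of $\phi$ are the hypersurfaces $V_c=\{\sum u_jf_j=c\}$ in $P\times\mathbb A^n$. They have the expected dimension, so $\phi$ is flat. If $c\neq0$, then $V_c$ is smooth over $P$ and thus has rational singularities.

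Now let $\mathfrak a=(f_1,\dots,f_n)\subset\cO_P$. On the product of the resolutions, the divisor $n_0^{-1}\sum\operatorname{div}(f_j)$ has simple normal crossings and coefficients $\leq1$, and the relative canonical divisor is effective. Hence the log discrepancy of any divisorial valuation $\nu$ over $P$ satisfies
\[
A_P(\nu)\geq\frac1{n_0}\sum_j\nu(f_j)\geq\frac n{n_0}\,\nu(\mathfrak a).
\]
As $A_P(\nu)>0$, this gives $A_P(\nu)>\nu(\mathfrak a)$.

Let $P'\to P$ be a log resolution of $\mathfrak a$, with $\mathfrak a\cO_{P'}=\cO(-F)$. By what precedes, the coefficients of $F-K_{P'/P}$ are $<1$; in particular $F$ is exceptional. The pull-back of $V_0$ to $P'\times\mathbb A^n$ is $V'+F\times\mathbb A^n$, where $V'$ is a vector subbundle of corank one. Being smooth over $P'$, the divisor $V'$ has simple normal crossings with the exceptional divisors. So $V_0$ is a prime divisor and the pair $(P\times\mathbb A^n,V_0)$ is purely log terminal. By adjunction \cite[5.50, 5.51]{KM}, $V_0$ is normal and log terminal. It therefore has rational singularities \cite[5.22]{KM}.
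\end{proof}

\begin{prop}\label{tail}
There exists $\theta>0$ such that $\mu_{y,v}\{H_v>R\}\ll R^{-\theta}$, uniformly in $v$, in $y\in Y^\circ(\Q_v)$ and in $R>0$.
\end{prop}

\begin{proof}
Let $p\notin S$. Cover $\cX$ by finitely many open subschemes $\mathscr W$ on which $\sum\rho_iD_i$ has an equation $f$; then $H_p=|f|_p^{-1}$ on $\mathscr W(\Z_p)$. For an open subset $\Omega\subset Y(\Q_p)$, let $\Sigma$ be the set of points of $\mathscr W(\Z_p)$ above $\Omega$ at which $H_p>R$. The morphism of Lemma~\ref{aux} sends $\Sigma^n\times\Z_p^n$ into $\Omega^n\times\{|c|_p<R^{-1}\}$. By Theorem~\ref{frs}(2),
\[
\tau_{X,p}(\Sigma)^n\ll\tau_{Y,p}(\Omega)^nR^{-1}.
\]
Summing over the $\mathscr W$, we obtain, with $\theta=1/n$,
\[
\int_\Omega\mu_{y,p}\{H_p>R\}\,d\tau_{Y,p}(y)\ll R^{-\theta}\tau_{Y,p}(\Omega).
\]
The integrand is lower semicontinuous on $Y^\circ(\Q_p)$ and $\Omega$ is arbitrary, so the bound holds at every point.

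For $v\in S$, cover $X(\Q_v)$ by finitely many compact sets, each contained in some $W(\Q_v)$. On such a set $H_v\asymp|f|_v^{-1}$, and $\tau_{X,v}$ is dominated by a smooth compactly supported measure on $W(\Q_v)$. The same argument applies with Theorem~\ref{frs}(1), the $u_j$ ranging over the unit ball.
\end{proof}

In particular $\int H_v^{\theta/2}d\mu_{y,v}\ll1$. By H\"older's inequality, for every measurable set $\Sigma$,
\begin{equation}\label{holder}
\int_\Sigma H_v^\kappa\,d\mu_{y,v}\ll\mu_{y,v}(\Sigma)^{1-2\kappa/\theta}
\qquad(0\leq\kappa\leq\theta/2).
\end{equation}
Fix $\delta>0$ with $\delta\leq\theta/8$ and $\rho_i\delta\leq1/128$ for all $i$. We write
\[
\sigma=\Re(s),\qquad s_i=1+\rho_i(s-1),
\]
and always assume $\sigma>1-\delta$. The $I_v$ are holomorphic in this half-plane.

\begin{lem}\label{bad}
Let $y\in Y^\circ(\Q_v)$ and $a\in\Q^m$.
\begin{enumerate}
\item One has $I_\infty(y,s,a)\ll(1+|s|)^{m+1}(1+|a|)^{-m-1}$, and $I_p(y,s,a)\ll1$ for $p\in S$.
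\item For $p\notin S$, one has $1\leq w_p(y)\leq1+C/p$ and
\[
|I_p(y,s,a)|\leq
\begin{cases}1+Cp^{-\sigma}&\text{if }\sigma\geq1,\\
1+Cp^{-1+2(1-\sigma)/\theta}&\text{if }\sigma\leq1.\end{cases}
\]
\end{enumerate}
\end{lem}

\begin{proof}
The bound $I_v\ll1$ follows from \eqref{holder}. The vector fields $\partial/\partial x_j$ extend to $X$ and are tangent to the $D_i$, so they send $\log H_\infty$ to smooth functions on the compact manifold $X(\R)$. Hence the derivatives of order $k$ in $x$ of $\Phi_\infty H_\infty^{-s}$ are $\ll(1+|s|)^kH_\infty^{-\sigma}$. Integrating by parts $m+1$ times on $\R^m$ proves (1).

Let $p\notin S$. The fibre $\cX_{\bar y}$ consists of an affine space and of a boundary with $O(p^{m-1})$ points. Thus $\mu_{y,p}\{H_p=1\}=1$. The average of $w_p$ over the residue class of $y$ modulo $p^k$ is $p^{-km}\#\pi^{-1}(y\bmod p^k)$, which is $1+O(1/p)$ by Theorem~\ref{frs}(2). Letting $k\to\infty$ gives $w_p(y)=1+O(1/p)$, that is, $\mu_{y,p}\{H_p>1\}\ll1/p$. On this last set $H_p\geq p$. This gives the bound for $\sigma\geq1$, and \eqref{holder} gives it for $\sigma\leq1$.
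\end{proof}

\section{The local Fourier transforms at good primes}\label{sec:good}

The computations of this section follow those of \cite{CT2}; we need to know how they depend on the fibre. For a number field $K$, let $r_K(p)$ be the number of its primes of norm $p$. Put $r_i(y,p)=r_{K_{i,y}}(p)$. If $p\notin S$ and $\bar y\in\cY^\circ$, this is the number of points of $\cY_i(\F_p)$ above $\bar y$. Let $h(y)=\log(2+H_Y(y))$.

\begin{prop}\label{triv}
Let $y\in Y(\Q)\setminus\cT$ and $p\notin S$, with $\bar y\in\cY^\circ$. Then
\[
I_p(y,s,0)=1+\sum_{i=1}^br_i(y,p)p^{-s_i}+O(p^{-4/3}).
\]
\end{prop}

\begin{proof}
We cut $X_y(\Q_p)$ into residue discs. Those in $\Z_p^m$ contribute $1$. Since $\delta\leq\theta/8$, inequality \eqref{holder} shows that
\begin{equation}\label{small}
\text{any $O(p^{m-2})$ discs contribute }O(p^{-3/2}).
\end{equation}
This disposes of the points of $D\setminus\bigcup D_i^\circ$.

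Let $y'\in\cY_i(\F_p)$ lie above $\bar y$. By the Lang--Weil estimate, the fibre of $D_i^\circ$ at $y'$ has $p^{m-1}(1+O(p^{-1/2}))$ points. On the disc of such a point, a local equation $u$ of $D_i$ is part of a system of coordinates, and the integral over the disc is
\[
p^{1-m}\int_{p\Z_p}|u|^{s_i-1}du=p^{1-m}\Big(1-\frac1p\Big)\frac{p^{-s_i}}{1-p^{-s_i}}.
\]
As $\Re(s_i)>127/128$, the point $y'$ contributes $p^{-s_i}+O(p^{-4/3})$.
\end{proof}

\begin{prop}\label{nontriv}
For $y\in Y(\Q)\setminus\cT$ and $a\in\Lambda$, there exist a set $J(y,a)\subset\{1,\dots,b\}$ and an integer $N(y,a)\geq1$ with the following properties. One has $\#J(y,a)=b$ if and only if $a=0$, one has $\log N(y,a)\ll h(y)+\log(2+|a|)$, and for $p\nmid N(y,a)$,
\[
I_p(y,s,a)=1+\sum_{i\in J(y,a)}r_i(y,p)p^{-s_i}+O(p^{-4/3}).
\]
Moreover, $\log|\operatorname{disc}K_{i,y}|\ll h(y)$.
\end{prop}

\begin{proof}
For a point $(a,y')$ of the scheme $\mathbb A^m\times\cY_i$, let $d(a,y')\geq0$ be the order of the pole of $\langle a,x\rangle$, as a function on the corresponding fibre of $\pi$, along the fibre of $D_i^\circ$ at $y'$. Near this divisor write $\langle a,x\rangle=g/u^d$, with $u$ an equation of $D_i$ and $g$ regular. Such an expression spreads out from the generic point of any integral subscheme. By noetherian induction, there is a finite stratification of $\mathbb A^m\times\cY_i$ such that $d$ is constant on each stratum and such that, if $d\geq1$, the zeros of $g$ on the divisor form a bounded family of varieties of dimension $\leq m-2$.

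Now fix $y$ and $a$. As $y\notin\cT$, there is only one closed point $y_i$ of $Y_i$ above $y$. Let $J(y,a)$ be the set of $i$ with $d(a,y_i)=0$. If $a\neq0$, then $\langle a,x\rangle$ is not constant on the projective variety $X_y$, so that $\#J(y,a)<b$.

Let $N(y,a)$ be the product of the primes $p$ for which one of the following holds: $p\in S$; $p\leq\max d$; $\bar y\notin\cY^\circ$; or some reduction modulo $p$ of some $(a,y_i)$ lies in another stratum than $(a,y_i)$. In each of the last two cases, one of finitely many fixed equations is non-zero at $y$, or at $(a,y_i)$, and vanishes at its reduction. The point $y_i$ has bounded degree and logarithmic height $\ll h(y)$. This gives the bound for $N(y,a)$. The field $K_{i,y}$ has bounded degree and is unramified outside $N(y,0)$, which gives the bound for its discriminant.

Let $p\nmid N(y,a)$. The function $\langle a,x\rangle$ is regular on the open orbit of the smooth $\Z_p$-scheme $\cX_y$, so its polar divisor is flat over $\Z_p$. Consequently $\psi_p(\langle a,x\rangle)=1$ on $\Z_p^m$ and on the discs of $D_i^\circ$ for $i\in J(y,a)$. These contribute as in Proposition~\ref{triv}.

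Let $i\notin J(y,a)$. By \eqref{small} we need only consider the discs of $D_i^\circ$ on which $g$ is a unit. Fix the coordinates other than $u$. As $p\nmid d$, the substitution $u\mapsto u\,(g(u)/g(0))^{-1/d}$ preserves the measure and the absolute value on $p\Z_p$. The integral in $u$ becomes
\[
\int_{p\Z_p}|u|^{s_i-1}\psi_p(cu^{-d})\,du,\qquad c\in\Z_p^*.
\]
The shell $|u|=p^{-k}$ contributes $0$ if $kd\geq2$, as one sees by multiplying $u$ by $1+p^{kd-1}\Z_p$. If $k=d=1$, it contributes $-p^{-1-s_i}$. So these discs give $O(p^{-4/3})$ in all.
\end{proof}

\section{The height zeta function of a fibre}\label{sec:fibre}

The following theorem extends to all number fields the work of OpenAI \cite{OA} on $\Q(\sqrt{-3})$. Liu \cite{Liu} proves it with a larger half-plane. A second proof is reported in the introduction of \cite{Ba}.

\begin{thm}\label{qrh}
The Dedekind zeta function of a number field has no zero with $\Re(s)>31/32$.
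\end{thm}

We use it only through one consequence. If $K$ has bounded degree and discriminant $d_K$, the explicit formula (see \cite[\S5.6--5.7]{IK}) gives
\[
\sum_{p\leq z}(r_K(p)-1)\log p\ll z^{63/64}\log(2|d_K|).
\]
By partial summation, for $z\geq2$ and $\Re(w)\geq127/128$,
\begin{equation}\label{primes}
\sum_{p>z}(r_K(p)-1)p^{-w}\ll|w|\,z^{-1/128}\log(2|d_K|),
\end{equation}
and the series converges locally uniformly.

For $y\in Y(\Q)\setminus\cT$ and $\sigma>1$, the Poisson formula reads
\begin{equation}\label{poisson}
\sum_{x\in\Q^m}\Phi(x,y)H(x,y)^{-s}=H_Y(y)^{\lambda-1}\sum_{a\in\Lambda}\prod_vI_v(y,s,a).
\end{equation}
Its use is justified by Lemma~\ref{bad}. Indeed, the function $H(\cdot,y)^{-\sigma}$ is integrable on $G(\A)$, and it changes by a bounded factor under translations in a compact set. So the periodization of $\Phi H^{-s}$ converges uniformly, and its Fourier series converges absolutely.

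Let $B$ be large and put
\[
L=\log B,\qquad\kappa=1/\log L,\qquad z=L^{400}.
\]
For $M\geq2$, define the truncated Euler product
\[
W_M(y)=w_\infty(y)\prod_{p\leq M}w_p(y)\Big(1-\frac1p\Big)^b.
\]
By Lemma~\ref{bad}, $0\leq W_M\ll(\log M)^C$. Let $\omega\geq0$ be a smooth function on $[0,\infty)$, constant near $0$ and supported in $[0,2]$. Its Mellin transform $\tilde\omega(s)=\int_0^\infty\omega(u)u^{s-1}du$ decreases rapidly in vertical strips.

\begin{prop}\label{fibre}
Let $y\in Y(\Q)\setminus\cT$, and suppose that $T=B/H_Y(y)^\lambda$ is at least $1/2$. Then
\begin{multline*}
\sum_{x\in\Q^m}\Phi(x,y)\,\omega\Big(\frac{H_X(x,y)}B\Big)\\
=\frac B{H_Y(y)}\bigg(\frac{\tilde\omega(1)W_z(y)}{(b-1)!\prod\rho_i}(\log T)^{b-1}
+O\big((\log L)^C(L^{b-2}+T^{-\kappa})\big)\bigg).
\end{multline*}
\end{prop}

\begin{proof}
Note that $h(y)\ll L$ and $|\log T|\ll L$. Let $a\in\Lambda$ and $J=J(y,a)$. For $\sigma>1$, write
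\[
\prod_vI_v(y,s,a)=F(s,a)\prod_{i\in J}\zeta(s_i).
\]
Put $E_p=I_p\prod_{i\in J}(1-p^{-s_i})$ and $\ell_p=\sum_{i\in J}(r_i(y,p)-1)p^{-s_i}$. Then
\[
F(s,a)=I_\infty\cdot\prod_{p\leq z}E_p\cdot\exp\Big(\sum_{p>z}\ell_p\Big)\cdot\prod_{p>z}E_pe^{-\ell_p}.
\]
We estimate these factors in the rectangle $|\sigma-1|\leq\kappa$, $|\Im(s)|\leq L$.

For $p\leq z$ one has $p^\kappa\ll1$, so the product over these primes is $\ll(\log L)^C$ by Lemma~\ref{bad}. By \eqref{primes}, the sum of the $\ell_p$ is holomorphic and $\ll L^2z^{-1/128}\ll1/L$. If $p>z$ does not divide $N(y,a)$, then $E_pe^{-\ell_p}=1+O(p^{-4/3})$ by Proposition~\ref{nontriv}. There remain $O(L+\log(2+|a|))$ primes $p>z$, and for each of them Lemma~\ref{bad} gives
\[
|E_pe^{-\ell_p}|\leq1+Cp^{-3/4}\leq1+1/L .
\]
Hence $F$ extends holomorphically to the rectangle and, $L$ being large,
\begin{equation}\label{F}
F(s,a)\ll(\log L)^C(1+|s|)^{m+1}(1+|a|)^{-m-1/2}.
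\end{equation}
For $a=0$ and $s=1$, the factors at the remaining primes are $1+O(1/z)$. Therefore
\begin{equation}\label{F0}
F(1,0)=W_z(y)\big(1+O(1/L)\big).
\end{equation}

By \eqref{poisson} and Mellin inversion, the sum to be computed is
\[
H_Y(y)^{\lambda-1}\sum_{a\in\Lambda}\frac1{2\pi\mathrm i}\int_{\sigma=1+1/L}
\tilde\omega(s)\,T^s\prod_vI_v(y,s,a)\,ds .
\]
On this line $\prod_pI_p\ll L^C$ by Lemma~\ref{bad}, and $|T^s|\ll T$. Move the part $|\Im(s)|\leq L$ of the line to $\sigma=1-\kappa$. We estimate the integrals after summation over $a$, which converges by \eqref{F} and Lemma~\ref{bad}(1). The two half-lines and the two horizontal segments give $O(T/L)$, by the decay of $\tilde\omega$. The new vertical segment gives $O(T^{1-\kappa}(\log L)^C)$.

We have crossed a pole of order at most $\#J$ at $s=1$. Cauchy's inequalities on the circle $|s-1|=\kappa$ show that the first $b$ Taylor coefficients of $F$ at $1$ are $\ll(\log L)^C(1+|a|)^{-m-1/2}$. Since $\#J<b$ for $a\neq0$, the sum of the residues is
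\[
T\Big(\frac{\tilde\omega(1)F(1,0)}{(b-1)!\prod\rho_i}(\log T)^{b-1}+O\big((\log L)^CL^{b-2}\big)\Big).
\]
We conclude by \eqref{F0} and the identity $H_Y(y)^{\lambda-1}T=B/H_Y(y)$.
\end{proof}

\section{The sum over the base}\label{sec:base}

It remains to average $W_z$. Put
\[
c=\alpha(Y)\beta(Y)\int_{X(\A)^{\Br}}\Phi\,d\tau_X .
\]

\begin{lem}\label{const}
As $M\to\infty$, $\int_{Y(\A)^{\Br}}W_M\,d\tau_Y$ tends to $\int_{X(\A)^{\Br}}\Phi\,d\tau_X$.
\end{lem}

\begin{proof}
The group $\Br(Y)/\Br(\Q)$ is finite, so $Y(\A)^{\Br}$ is open and closed. For large $M$ it is therefore the inverse image of a subset $\Omega_M$ of $\prod_{v\leq M}Y(\Q_v)$, where $v\leq M$ includes the real place. Denote by a star the leading coefficient at $s=1$. By the definitions of $\tau_Y$ and $w_v$, the first integral is
\[
(1+o(1))\,L^*(1,\Pic\overline Y)\prod_{p\leq M}\frac{(1-1/p)^b}{L_p(1,\Pic\overline Y)}
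\int_{\pi^{-1}(\Omega_M)}\prod_{v\leq M}\Phi_v\,d\tau_{X,v}.
\]
Mertens' theorem for $k_i$ says that
\[
\prod_{p\leq M}(1-1/p)\sim\zeta_{k_i}^*(1)\prod_{p\leq M}\zeta_{k_i,p}(1)^{-1}.
\]
By Proposition~\ref{geom}, the expression above is thus asymptotic to the partial product which defines the second integral.
\end{proof}

\begin{prop}\label{mean}
As $B\to\infty$, uniformly for $\exp(\sqrt L)\leq R\leq2B$,
\[
\sum_{y\notin\cT,\ H_Y(y)\leq R}W_z(y)=(c+o(1))\,R(\log R)^{t-1}.
\]
\end{prop}

\begin{proof}
Let $\E$ denote the average over the points $y\notin\cT_0$ of height $\leq R$. By \cite[Th.~3.6.2]{Se}, there are infinitely many primes $p$ for which $\cT$ occupies at most a fixed proportion $<1$ of $\cY(\F_p)$. So (SW) implies $\E(1_{\cT})\to0$.

Fix $M$ larger than the primes in $S$ and those excluded in (SW). The function $W_M$ on $Y(\A)$ is bounded, and it is continuous outside a closed set of measure zero. Hence (MP) for $Y$ applies to $W_M$, with $\cT$ in place of $\cT_0$. In view of Lemma~\ref{const}, it suffices to show that
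\begin{equation}\label{goal}
\lim_{M\to\infty}\ \limsup_{B\to\infty}\ \sup_R\ \E\big(1_{y\notin\cT}\,|W_z-W_M|\big)=0 .
\end{equation}

For $p>M$, consider the function on $\cY(\F_p)$ which counts the points of $\coprod\cY_i(\F_p)$ above a given point. By the Lang--Weil estimate its mean is $\sum_ir_{k_i}(p)+O(p^{-1/2})$. Let $\xi_p$ be this function minus its mean; it is bounded uniformly in $p$. Let $\chi_p$ be the characteristic function of $(\cY\setminus\cY^\circ)(\F_p)$; its mean is $O(1/p)$. Proposition~\ref{triv} and Lemma~\ref{bad} give, for $y\notin\cT$,
\[
\log\Big(w_p(y)\Big(1-\frac1p\Big)^b\Big)
=\frac{\xi_p(\bar y)}p+\sum_i\frac{r_{k_i}(p)-1}p+O\Big(\frac{\chi_p(\bar y)}p+p^{-4/3}\Big).
\]

Put $M_j=M^{2^j}$. For the $O(\log\log z)$ indices $j\geq0$ with $M_j<z$, let
\[
\Delta_j(y)=\Big|\sum\frac{\xi_p(\bar y)}p\Big|+\sum\frac{\chi_p(\bar y)}p,
\]
both sums being over $M_j<p\leq\min(M_{j+1},z)$. The $\Delta_j$ are uniformly bounded, because the sum of $1/p$ over each block is. Applying \eqref{primes} to the fields $k_i$, we get
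\[
W_z=W_M\exp\Big(O\Big(M^{-1/128}+\sum_j\Delta_j\Big)\Big).
\]
Adding the blocks one at a time gives
\[
|W_z-W_M|\ll(\log M)^C\Big(M^{-1/128}+\sum_je^{Cj}\Delta_j\Big).
\]

Now $z\leq(\log R)^{800}$, so (SW) applies with $q=p$ and $q=pp'$ for distinct primes $p,p'\in(M,z]$. It gives
\[
\E(\chi_p)\ll1/p+(\log R)^{-\eta},\qquad\E(\xi_p\xi_{p'})\ll(\log R)^{-\eta}.
\]
By the Cauchy--Schwarz inequality, $\E(\Delta_j)\ll M_j^{-1/2}+(\log R)^{-\eta/3}$. The average in \eqref{goal} is therefore
\[
\ll(\log M)^C\big(M^{-1/128}+(\log L)^CL^{-\eta/6}\big),
\]
which proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We sum Proposition~\ref{fibre} over $y\notin\cT$. The fibres with $T<1/2$ do not contribute, as $H\geq1$. By (MP) for $Y$, the sum of $H_Y(y)^{-1}$ over a dyadic range of heights around $R\geq2$ is $\ll(\log R)^{t-1}$. So the error terms add up to
\[
O\big(B(\log L)^C(L^{b+t-2}+L^{t-1}/\kappa)\big)=o(BL^{b+t-1}).
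\]
The main terms with $H_Y(y)\leq\exp(\sqrt L)$ give $O(B(\log L)^CL^{b-1+t/2})$, which is also negligible. For the others, Proposition~\ref{mean} and partial summation give
\[
B\,\frac{\tilde\omega(1)\,c+o(1)}{(b-1)!\prod\rho_i}\int_0^{L/\lambda}u^{t-1}(L-\lambda u)^{b-1}du .
\]
The integral equals $\lambda^{-t}L^{b+t-1}(t-1)!\,(b-1)!/(b+t-1)!$. By Proposition~\ref{geom}, the total is
\[
\Big(\tilde\omega(1)\,\alpha(X)\beta(X)\int_{X(\A)^{\Br}}\Phi\,d\tau_X+o(1)\Big)B(\log B)^{b+t-1}.
\]
Since $\Phi\geq0$ and $\tilde\omega(1)=\int\omega$, we obtain (MP) by approximating the characteristic function of $[0,1]$ from above and from below.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
The hypothesis on the singularities was used only in \S\ref{sec:unif}, and we avoid it by changing $\Phi$. For $v\in S$, take $0\leq\Phi_v\leq1$ with compact support in $\pi^{-1}(Y^\circ(\Q_v))$. For $p\notin S$, let $\Phi_p$ be the characteristic function of the points at which $H_p=1$ or $\bar y\in\cY^\circ$. It is invariant under $\Z_p^m$.

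The morphism $\pi$ is smooth over $\cY^\circ$. So the proof of Proposition~\ref{tail} still gives its conclusion for $y\in\cY^\circ(\Z_p)$ if $p\notin S$, and for $y$ in a fixed compact subset of $Y^\circ(\Q_v)$ if $v\in S$. If $p\notin S$ and $\bar y\notin\cY^\circ$, then $w_p(y)=1$ and $|I_p(y,s,a)|\leq1$. Hence Lemma~\ref{bad} holds for this $\Phi$, and \S\S\ref{sec:good}--\ref{sec:base} prove the formula (MP) for it without change.

The points at which $\Phi_p=0$ reduce into $D\cap\pi^{-1}(\cY\setminus\cY^\circ)$, which has codimension $\geq2$. They form a proportion $O(p^{-2})$ of $X(\Q_p)$, independently of $S$. Taking $S$ large, and then the $\Phi_v$ with $v\in S$ close to $1$ in measure, we make $\int(1-\Phi)\,d\tau_X$ as small as we wish. Since $\Phi\leq1$, the theorem follows.
\end{proof}

\section{Examples}\label{sec:ex}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $x_0=0$ be the hyperplane $\P^{m-1}$, and let $f(x_1,\dots,x_m;y)=0$ be an equation of $Z$, locally on $Y$. Translations preserve the ideal $(x_0,f)$. So $\G_a^m$ acts on the blow-up $X$, which is smooth and contains $\G_a^m\times Y$.

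Locally, $X$ is given by $x_0w=fw'$ with $(w:w')\in\P^1$. Since $f(\cdot\,;y)\neq0$ for all $y$, the fibres of $X\to Y$ are integral of dimension $m$, and the morphism is flat. Near a singular point, a fibre has an equation $x_0w=g$, where $g$ is a non-zero polynomial in $m-1$ other variables. Choose a line through the point on which $g$ is not identically zero. Projection along this line exhibits the fibre as a deformation, over $\mathbb A^{m-2}$, of a surface singularity of type $A$. By Elkik's theorem \cite{El}, it has rational singularities. Theorem~\ref{main} applies.
\end{proof}

Suppose that $Y=\P^r$ and that $Z$ has bidegree $(d,d')$, with $d\geq1$. Let $h$ and $l$ be the two hyperplane classes, and $E$ the exceptional divisor. The class $dh+d'l-E$ is globally generated, and it is ample relative to $\P^m\times\P^r$. Since
\[
-K_X=(dh+d'l-E)+(m+1-d)h+(r+1-d')l,
\]
the variety $X$ is Fano when $d\leq m$ and $d'\leq r$. A connected group of automorphisms of $X$ descends to $\P^m\times\P^r$ and preserves $Z$. It cannot have a dense orbit if the hypersurfaces $Z_y$ vary in moduli.

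Finally, we show that a Zariski dense thin set is sometimes necessary. Take $m=r=2$, let $Z_1,Z_2\subset\P^1\times\P^2$ be general divisors of bidegree $(2,1)$, and let $X_1,X_2$ be the corresponding blow-ups. Put $X=X_1\times_{\P^2}X_2$. This is the blow-up of $\P^2\times\P^2\times\P^2$ along two smooth centres, which meet transversally by Bertini's theorem. So $X$ is a smooth sixfold of Picard rank $5$. With the obvious notation,
\[
-K_X=(2h_1+l-E_1)+(2h_2+l-E_2)+(h_1+h_2+l)
\]
is ample. The fibres are products of surfaces with rational singularities. By Theorem~\ref{main}, $X$ satisfies (MP), with order of growth $B(\log B)^4$.

On the other hand, the equations of $Z_1$ and $Z_2$ are linear in $y$, so the surface $Z_1\times_{\P^2}Z_2$ is birational to $\P^1\times\P^1$. The images $y$ of its rational points are therefore Zariski dense in $\P^2$. For general such $y$, the fibre $X_y$ is a product of two split del Pezzo surfaces of degree $7$, and has Picard rank $6$. By \cite{CT2}, every dense open subset of $X$ then contains $\gg B(\log B)^5$ rational points of height $\leq B$.

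\end{document}
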